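\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Coro}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\e{{\varepsilon}}
\def\PH{\operatorname{PH}^1_{c=1}(M)}
\def\htop{h_{\rm top}}
\def\Int{\operatorname{int}}

\begin{document}

\title{Entropy properties of transitive partially hyperbolic diffeomorphisms}
\author{Claude}
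\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $C^1$ partially hyperbolic diffeomorphisms with one-dimensional center. We show that every transitive one has a $C^1$-neighborhood on which the topological entropy is continuous, and in which every diffeomorphism has ergodic measures of all entropies from zero to its topological entropy. This proves the Saghin--Yang conjecture and Katok's intermediate entropy conjecture near all transitive systems of this class. Nothing is assumed about Lyapunov exponents, minimality of foliations, blenders or integrability of the center. Since horseshoes need not exist, we replace them by robust families of strong unstable or strong stable discs.
\end{abstract}

\tableofcontents

\section{Introduction}

How does topological entropy change under perturbation, and which values are taken by the entropies of ergodic measures? For $C^{1+\alpha}$ surface diffeomorphisms, Katok's horseshoes \cite{Ka} show that the topological entropy is lower semi-continuous, and that every number in $[0,\htop(f))$ is the entropy of an ergodic measure. The second conclusion is the \emph{intermediate entropy property}, which Katok conjectured in all dimensions. Lin and Tian \cite{LT} recently disproved this. On every closed manifold of dimension at least three they built $C^\infty$ diffeomorphisms whose ergodic measures have exactly two entropies, and which are limits of diffeomorphisms of zero entropy.

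Both questions remain meaningful for partially hyperbolic diffeomorphisms with one-dimensional center. There the topological entropy is upper semi-continuous \cite{LVY}, and Saghin and Yang \cite{SY} conjectured that it is continuous. They proved this near time-one maps of Anosov flows; see also \cite{HSX,W} for systems with homological or center stability assumptions. With a two-dimensional center, lower semi-continuity can fail \cite{HSX}.

The difficulty lies in measures with zero center exponent. Outside the classical families, such as the one treated in \cite{U}, they have been handled by approximation with horseshoes. In \cite{DGS,YZ} this uses blenders and minimal strong foliations. D\'iaz, Gelfert, Rams and Zhang \cite{DGRZ} use the same ingredients to prescribe the entropy and the center exponent together, and part of their work needs only one minimal foliation. The result closest to ours is due to Zhang \cite[Theorem A]{Z}. He obtains continuity and the intermediate entropy property in a neighborhood of $f$ under two hypotheses: $f$ is mostly expanding, and its strong stable foliation is minimal.

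In this paper the first hypothesis is removed and the second is weakened to transitivity.

\subsection{Statements of the results}

Let $M$ be a closed connected manifold. We write $\PH$ for the open set of $C^1$ diffeomorphisms with a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded and $\dim E^c=1$. The strong foliations are denoted by $\cF^s$ and $\cF^u$. The \emph{center exponent} of an ergodic measure $\mu$ is $\chi^c(\mu)=\int\log\|Df|_{E^c}\|\,d\mu$. A diffeomorphism is \emph{transitive} if it has a dense forward orbit.

\begin{theoremalph}\label{t.A}
Every transitive $f\in\PH$ has a $C^1$-open neighborhood $\cU$ such that
\begin{itemize}
\item[--] the function $g\in\cU\mapsto\htop(g)$ is continuous;
\item[--] for all $g\in\cU$ and $a\in[0,\htop(g)]$, some ergodic measure of $g$ has entropy $a$.
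\end{itemize}
\end{theoremalph}

\begin{Remark}
A minimal strong foliation forces transitivity, so Theorem~\ref{t.A} contains \cite[Theorem A]{Z}. The members of $\cU$ are not required to be transitive. The approximation by horseshoes obtained in \cite{Z} is not part of our conclusion, and it is false in this generality: the time-one map of a mixing Anosov flow has no hyperbolic measure.
\end{Remark}

For conservative systems, \cite[Corollary B]{Z} assumes a positive center exponent and a minimal foliation. Accessibility alone is enough.

\begin{Coro}\label{c.B}
The conclusions of Theorem~\ref{t.A} hold on a $C^1$-open set containing all accessible volume-preserving elements of $\PH$. For each $1\le k\le\infty$, this set contains a $C^k$-dense subset of the volume-preserving $C^k$ elements of $\PH$.
\end{Coro}

Transitivity enters in only one case of the proof. That case is also excluded by a bound on center lengths in one direction of time.

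\begin{theoremalph}\label{t.C}
Suppose that $f\in\PH$ preserves a foliation tangent to $E^c$, and that $\sup_{n\ge0}\operatorname{length}(f^n\sigma)<\infty$ for each compact arc $\sigma$ in a leaf. Then $\htop$ is continuous at $f$ in the $C^1$ topology, and every $a\in[0,\htop(f)]$ is the entropy of an ergodic measure of $f$.
\end{theoremalph}

This applies to all discretized Anosov flows, transitive or not, since they act quasi-isometrically on their center foliation \cite{Ma}. We do not settle the two conjectures on all of $\PH$; Remark~\ref{r.left} describes what is left.

Our substitute for a horseshoe is a \emph{branching system}. This is a compact set $H$ such that the strong unstable disc at each point of $H$ has an iterate containing many disjoint discs of the same size, all centered in the interior of $H$. Section~\ref{s.exist} shows that a measure with zero center exponent yields such a system for $f$ or $f^{-1}$, with almost no loss of entropy. Section~\ref{s.proofs} shows that a branching system gives a robust lower bound for the entropy, and ergodic measures of all smaller entropies.

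Several ingredients have precedents. Uniform growth of unstable discs was used for lower semi-continuity in \cite{HSX,SY}. Studying a bundle of center curves in place of a center foliation is the idea of Crovisier's central models \cite{C}. Lemma~\ref{l.slide} is a finite-time relative of plaque expansivity \cite{HPS}. Reaching an exact entropy through successive approximations is familiar from \cite{Gr,LO}, and the count in Lemma~\ref{l.thin} is analogous to upper bounds for invariance entropy \cite{CK}.

\section{Preliminaries}

\subsection{Entropy}

Put $d_n(x,y)=\max_{0\le j\le n}d(f^jx,f^jy)$, and let $B_n(x,\rho)$ be the open ball for $d_n$. We use three known results.

\begin{Theorem}[\cite{BK}]\label{t.BK}
Let $\nu$ be a non-atomic invariant measure of a diffeomorphism $f$, and let
$h_\nu(x,\rho)=\liminf_n-\frac1n\log\nu(B_n(x,\rho))$. Then $\int\lim_{\rho\to0}h_\nu(x,\rho)\,d\nu=h_\nu(f)$.
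\end{Theorem}

Since $h_\nu(fx,\rho)\le h_\nu(x,\rho)$, the function $h_\nu(\cdot,\rho)$ is almost everywhere constant when $\nu$ is ergodic.

\begin{Theorem}[\cite{LVY,DFPV,Bo}]\label{t.usc}
Every $f\in\PH$ is entropy expansive. Thus there is $\rho_0(f)>0$ such that, for any compact invariant set $Y$, $\htop(f,Y)$ is the exponential growth rate of the least number of sets of $d_n$-diameter at most $\rho_0(f)$ that cover $Y$. Moreover $\nu\mapsto h_\nu(f)$ is upper semi-continuous, and $\htop$ is upper semi-continuous at $f$.
\end{Theorem}

\begin{Theorem}[\cite{Ka,Ge}]\label{t.horse}
Let $f\in\PH$ and let $\mu$ be ergodic, with $\chi^c(\mu)\ne0$ and $0\le a<h_\mu(f)$. Then $f$ has a hyperbolic basic set of entropy larger than $a$. In particular $f$ has an ergodic measure of entropy $a$, and $\htop>a$ near $f$.
\end{Theorem}

\subsection{The space of center curves}

Let $f\in\PH$. A \emph{center arc} is a compact regular $C^1$ arc tangent to $E^c$. Let $\cC$ be the space of unit speed $C^1$ curves $\gamma:\RR\to M$ tangent to $E^c$, with the topology of locally uniform convergence. It is compact and metrizable. By Peano's theorem, every point and every center arc lies on such a curve. Define
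\[
\alpha_\gamma(t)=\int_0^t\|Df(\gamma'(s))\|\,ds,\qquad F\gamma=f\circ\gamma\circ\alpha_\gamma^{-1},\qquad \Phi(\gamma,t)=(F\gamma,\alpha_\gamma(t)).
\]
Then $F$ and $\Phi$ are homeomorphisms of $\cC$ and $\cC\times\RR$. For $n\in\ZZ$ we write $\Phi^n(\gamma,t)=(F^n\gamma,\alpha^n_\gamma(t))$. The maps $\alpha_\gamma^n$ are increasing and fix $0$. The projection $\pi(\gamma,t)=\gamma(t)$ satisfies $\pi\circ\Phi=f\circ\pi$. We denote by $\omega(\gamma,t)\subset\cC\times\RR$ the $\omega$-limit set under $\Phi$, which may be empty.

The map $\gamma\mapsto\gamma(0)$ makes $f$ a topological factor of $F$. Hence every ergodic measure of $f$ has an ergodic lift to $\cC$.

\subsection{Strong leaves near a center curve}

Fix $f_0\in\PH$. By \cite{Go} there are a smooth metric, a neighborhood $\cU_0$ of $f_0$ and constants $0<\lambda<1<\Lambda$ such that each $f\in\cU_0$ satisfies
\[
\|Df|_{E^s}\|\le\lambda,\qquad\|Df^{-1}|_{E^u}\|\le\lambda,\qquad\|Df^{\pm1}\|\le\Lambda .
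\]
From now on $f\in\cU_0$. All statements about $f$ will also be used for $f^{-1}$, with $s$ and $u$ exchanged.

Let $d^s,d^u$ be the distances in strong leaves, and let $\cF^s_\rho(x),\cF^u_\rho(x)$ be the closed balls for them. A \emph{stable} or \emph{unstable leg} is a shortest path in a strong leaf, and a \emph{center leg} is a center arc. The length of an iterated strong leg always means the leaf distance between its ends. Legs may be trivial.

The union of the local strong stable leaves through a short center arc is a $C^1$ submanifold tangent to $E^s\oplus E^c$. This is \cite[Proposition 3.4]{BBI}; see \cite[Section 2]{Ma} for the statement in our setting. By iteration, the union of the full leaves is an immersed manifold of the same kind.

\begin{Lemma}\label{l.local}
After shrinking $\cU_0$, there are $K\ge1$ and $r_0\in(0,1)$ such that the following hold for all $f\in\cU_0$ and $\gamma\in\cC$.
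\begin{enumerate}
\item[(a)] If $x$ is joined to $y$ by one leg of each type, in any order, each of length at most $r_0$, then each has length at most $Kd(x,y)$.
\item[(b)] If $d(x,\gamma(t_0))\le r_0/K$, there are $t$ and $w\in\cF^u(x)\cap\cF^s(\gamma(t))$ such that $d^u(x,w)$, $d^s(w,\gamma(t))$ and $|t-t_0|$ are at most $Kd(x,\gamma(t_0))$.
\item[(c)] Let $w\in\cF^u(x)\cap\cF^s(\gamma(t))$, $d^u(x,w)<\rho$ and $\e>0$. For $(x',\gamma')$ close to $(x,\gamma)$ there is $w'\in\cF^u(x')\cap\cF^s(\gamma'(t'))$ with $d^u(x',w')<\rho$ and $|t'-t|<\e$.
\item[(d)] Let $t_1<t_0<t_2$ and $w\in\cF^s(\gamma(t_0))$, with $t_2-t_1+d^s(w,\gamma(t_0))\le r_0/(2K)$. Then $w$ is interior to a center arc whose interior lies in $\bigcup_{t_1<t<t_2}\cF^s(\gamma(t))$ and whose endpoints lie in $\cF^s_{r_0/2}(\gamma(t_1))\cup\cF^s_{r_0/2}(\gamma(t_2))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In small charts, the three bundles of every $f\in\cU_0$ lie in narrow cones around three fixed complementary subspaces. The chord of a short leg lies in the corresponding cone and has length comparable to the leg. This gives (a).

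The union $\Sigma$ of the balls $\cF^s_{2r_0}(\gamma(t))$, $|t-t_0|\le 2r_0$, is a graph of small Lipschitz constant over a domain in the center-stable subspace. Local unstable leaves are such graphs over the unstable subspace, so those passing near $\gamma(t_0)$ cross $\Sigma$ exactly once. With (a), and after enlarging $K$, this gives (b). The local solution $(t,w)$ is unique, so it is continuous in $(x,\gamma)$. To get (c), iterate forward until the stable leg is short and apply this continuity at the image of $w$.

For (d), use Peano's theorem in $\Sigma$ to follow $E^c$ from $w$ in both directions. While the current point lies on the local leaf of $\gamma(t)$ with $t\in[t_1,t_2]$, item (a) bounds the center leg from $w$ and the stable leg to $\gamma(t)$ by $Kd(w,\gamma(t))\le r_0/2$. So the curve reaches the leaf of $\gamma(t_1)$ or $\gamma(t_2)$ before it can leave $\Sigma$.
\end{proof}

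We also take $r_0$ so small that unstable balls of radius at most $r_0$ are uniformly bi-Lipschitz to Euclidean balls.

\begin{Lemma}\label{l.slow}
Given $\e>0$, the following holds for large $n$. If $\|Df^j|_{E^c(y)}\|\le e^{\e n/2}$ for $0\le j\le n$, and $\sigma$ is a center arc from $y$ of length at most $Ke^{-\e n}$, then $f^j\sigma$ has length at most $Ke^{-\e n/4}$ for $0\le j\le n$.
\end{Lemma}

\begin{proof}
For large $n$, the function $\log\|Df|_{E^c}\|$ varies by at most $\e/4$ on arcs of length $Ke^{-\e n/4}$. By induction, $f^j\sigma$ has length at most $Ke^{-\e n}e^{\e n/2}e^{\e j/4}$.
\end{proof}

\subsection{Branching systems}

Fix a \emph{scale} $0<r\le r_0/(100K^2\Lambda)$ and put
\[
D_n(y)=f^{-n}\big(\cF^u_r(f^ny)\big).
\]
Note that $D_n(y)\subset\cF^u_{r\lambda^n}(y)$, and that $d_n(y,z)\le r$ for $z\in D_n(y)$. We call $y$ an \emph{$n$-child} of $x$ if $D_n(y)\subset\{z\in\cF^u(x):d^u(x,z)<r\}$. The child \emph{lands} at $f^ny$. Children are \emph{disjoint} if their discs $D_n(y)$ are pairwise disjoint.

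\begin{Definition}
A \emph{branching system} of time $n\ge1$ and degree $k\ge2$ is a pair $(H,V)$, with $H\ne\emptyset$ compact and $V$ open, such that each $x\in H$ has $k$ disjoint $n$-children which land in $\Int H$ and whose discs lie in $V$. Its \emph{rate} is $\frac1n\log k$.
\end{Definition}

Compact pieces of unstable leaves vary continuously with the point and the diffeomorphism. So having $k$ such children is an open condition on $(x,f)$. Since $H$ is compact, a branching system for $f$ is also one for all nearby diffeomorphisms. For the same reason there is a \emph{margin} $\delta>0$ such that the children $y$ of every $x\in H$ can be chosen with
\begin{equation}\label{e.margin}
D_n(y)\subset\cF^u_{r-\delta}(x),\qquad B(D_n(y),\delta)\subset V,\qquad B(f^ny,\delta)\subset H .
\end{equation}
The next lemma lets the time depend on the point.

\begin{Lemma}\label{l.uniform}
Let $H\neq\emptyset$ be compact and $0\le a<h$. Suppose that each $x\in H$ has, for some $n=n(x)\ge1$, at least $e^{nh}$ disjoint $n$-children landing in $\Int H$. Then $f$ has a branching system of rate larger than $a$.
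\end{Lemma}

\begin{proof}
By openness and compactness we may choose the children with $n(x)\le n_1$ and with a common margin $\delta$. Put $H'=\bigcup_{j=0}^{n_1}f^{-j}H$. Let $x\in H'$, say $f^jx\in H$ with $j\le n_1$.

Form a tree with root $(x,j)$. The successors of a vertex $(y,m)$ are the pairs $(f^{-m}y',m+n)$, where $y'$ runs over the chosen $n$-children of $f^my\in H$. The discs $D_m(y)$ decrease along branches and are disjoint for incomparable vertices. Apart from that of the root, they lie in $\cF^u_{r-\delta}(x)$.

Take $N>n_1$ and stop each branch at its first vertex with $m\ge N$, so that $m<N+n_1$. Give mass one to the root, and divide the mass of each vertex equally among its successors. A stopped vertex gets mass at most $e^{-h(N-n_1)}$, so there are at least $e^{h(N-n_1)}$ of them. For these vertices the balls $\cF^u_{r\Lambda^{-n_1}}(f^Ny)\subset f^ND_m(y)$ are disjoint. Hence we can select a proportion of them, bounded below independently of $N$ and $x$, for which the points $f^Ny$ are more than $2r$ apart in their leaf.

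If $r\lambda^N<\delta$, the selected points are disjoint $N$-children of $x$. They land in $f^{-(m-N)}(\Int H)\subset\Int H'$. For large $N$, the pair $(H',M)$ is the required system.
\end{proof}

\section{Existence of branching systems with large rate}\label{s.exist}

Say that $f$ is \emph{$\eta$-transitive} if there is $J$ such that, for all $p,q\in M$, some $z\in B(q,\eta)$ and some $0\le j\le J$ satisfy $f^jz\in B(p,\eta)$. By compactness of $M\times M$, this is an open condition, and a transitive diffeomorphism satisfies it for every $\eta>0$. Set
\begin{equation}\label{e.eta}
\ell=\frac{r_0}{4K\Lambda},\qquad \eta=\frac{\ell}{10K^3}.
\end{equation}
These numbers depend only on $\cU_0$, and not on the scale $r$.

\begin{Theorem}\label{t.key}
Let $f\in\cU_0$ be $\eta$-transitive, or satisfy the hypothesis of Theorem~\ref{t.C}. Let $\mu$ be ergodic, with $\chi^c(\mu)=0$ and $0\le a<h_\mu(f)$. Then, at every sufficiently small scale $r$, either $f$ or $f^{-1}$ has a branching system of rate larger than $a$.
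\end{Theorem}

The idea is as follows. An unstable disc near a typical point meets the stable leaves of many typical center curves $\gamma$, at certain heights $t$. If these heights return to bounded values, the disc branches at the rate $h_\mu(f)$. We then look for a set $H$ on which the heights can be kept under control. This is possible without any recurrence hypothesis, unless center curves are drawn in from infinity on one side and pushed out to infinity on the other. In that last case, transitivity shows that $f$ and $f^{-1}$ cannot both fail.

Throughout the section, fix $a<h<h_1<h_\mu(f)$ and an ergodic lift $\hat\mu$ of $\mu$ to $\cC$. By Theorem~\ref{t.BK}, for all small $r$ we have
\begin{equation}\label{e.scale}
h_\mu(y,11Kr)>h_1\quad\text{for $\mu$-almost every }y,
\end{equation}
both for $f$ and for $f^{-1}$. Fix such an $r$.

\subsection{Generating children from typical orbit segments}

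The first lemma transports closeness of orbit segments along center curves. It makes no assumption about the curves at intermediate times.

\begin{Lemma}\label{l.slide}
Let $0<\rho\le r_0/(8K^2\Lambda)$. Write $\Phi^n(\gamma,t)=(\gamma_n,t_n)$ and $\Phi^n(\gamma',t')=(\gamma'_n,t'_n)$, where $\gamma,\gamma'\in\cC$ and $n\ge1$. Suppose that
\begin{itemize}
\item $|t-t'|\le\rho$, and $d(\gamma(s),\gamma'(s))\le\rho$ for $|s|\le|t|$;
\item $|t_n-t'_n|\le\rho$, and $d(\gamma_n(s),\gamma'_n(s))\le\rho$ for $|s|\le|t_n|$;
\item $d_n(\gamma(t),\gamma'(t'))\le\rho$.
\end{itemize}
Then $d_n(\gamma(0),\gamma'(s_0))\le2K\rho$ for some $s_0$ with $|s_0|\le Kd(\gamma(0),\gamma'(0))$.
\end{Lemma}

\begin{proof}
Let $I$ be the segment between $0$ and $t$. Call $s\in I$ \emph{$\theta$-matched} if, for some $s'$, the three numbers
\[
|s-s'|,\qquad|\alpha^n_\gamma(s)-\alpha^n_{\gamma'}(s')|,\qquad d_n(\gamma(s),\gamma'(s'))
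\]
are at most $\theta$. We claim that a $4K\rho$-matched point is $2K\rho$-matched.

Let $s'$ match $s$ with $\theta=4K\rho$. Lemma~\ref{l.local}(b) gives an unstable leg from $\gamma(s)$ to a point $w$, a stable leg from $w$ to some $\gamma'(s'')$, and a center leg from there to $\gamma'(s')$. Each has length at most $4K^2\rho$. The same bound holds at all times $j\le n$. Indeed, if it holds at time $j-1$, then the legs have length at most $r_0$ at time $j$, and Lemma~\ref{l.local}(a) restores it.

At time $0$, replace the center leg by the arc of $\gamma'$ from $s''$ to $s$, whose length is at most $4K^2\rho+4K\rho\le r_0$. The new path joins $\gamma(s)$ to $\gamma'(s)$. By Lemma~\ref{l.local}(a),
\begin{equation}\label{e.slide}
\max\{d^s(w,\gamma'(s'')),\,|s''-s|\}\le Kd(\gamma(s),\gamma'(s))\le K\rho .
\end{equation}
The same argument at time $n$ bounds $d^u(f^n\gamma(s),f^nw)$ and $|\alpha^n_{\gamma'}(s'')-\alpha^n_\gamma(s)|$ by $K\rho$. Stable legs shrink forward and unstable legs shrink backward. So both strong legs have length at most $K\rho$ at all times $0,\dots,n$, and $s''$ matches $s$ with $\theta=2K\rho$. This proves the claim.

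The set of $2K\rho$-matched points is closed and contains $t$. By the claim it is open in $I$, so it contains $0$. Apply the construction once more at $s=0$ and take $s_0=s''$. The bound on $|s_0|$ is \eqref{e.slide}.
\end{proof}

Let $O\subset M$ be open. A point $x$ is \emph{$O$-good} if the following holds for a set of curves $\gamma$ of positive outer $\hat\mu$-measure: there are $t\in\RR$ and $w\in\cF^u(x)\cap\cF^s(\gamma(t))$ with
\[
d^u(x,w)<r/2\qquad\text{and}\qquad\pi(\omega(\gamma,t))\cap O\ne\emptyset .
\]

\begin{Proposition}\label{p.good}
An $O$-good point has, for some $n\ge1$, at least $e^{nh}$ disjoint $n$-children landing in $O$. Consequently, if all points of a non-empty compact set $H$ are $(\Int H)$-good, then $f$ has a branching system of rate larger than $a$.
\end{Proposition}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{l.uniform}. Let $x$ be $O$-good, and choose $t_\gamma,w_\gamma$ for each curve in the definition. Take $\e>0$ with $\e\dim M<h_1-h$. By \eqref{e.scale}, the equality $\chi^c(\mu)=0$ and countable subadditivity, there are $R\ge1$ and a set $\cE$ of positive outer measure such that each $\gamma\in\cE$ satisfies:
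\begin{enumerate}
\item[(i)] $|t_\gamma|\le R$ and $d^s(w_\gamma,\gamma(t_\gamma))\le R$;
\item[(ii)] $\mu(B_n(\gamma(0),11Kr))\le Re^{-nh_1}$ and $\|Df^n|_{E^c(\gamma(0))}\|\le Re^{\e n/4}$ for all $n\ge0$;
\item[(iii)] $|\alpha_\gamma^n(t_\gamma)|\le R$ and $B(f^n\gamma(t_\gamma),1/R)\subset O$ for infinitely many $n\geq 0$.
\end{enumerate}
Let $\cE_n$ be the set of $\gamma\in\cE$ for which the conditions in (iii) hold at time $n$. By the Borel--Cantelli lemma, $\cE_n$ has outer measure at least $n^{-2}$ for infinitely many $n$. Take such an $n$, large.

Choose a maximal family $w_1,\dots,w_k$ among the points $w_\gamma$, $\gamma\in\cE_n$, whose images under $f^n$ are more than $2r$ apart in $\cF^u(f^nx)$. These are disjoint $n$-children of $x$. They land in $O$ because $R\lambda^n<1/R$. It remains to bound $k$ from below.

Fix $j_0$ with $2R\lambda^{j_0}\le r$. Fix a finite partition of $\cC\times[-R,R]$, independent of $n$, such that two pairs in the same cell satisfy
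\[
|t-t'|\le r,\qquad\sup_{|s|\le R}d(\gamma(s),\gamma'(s))\le r,\qquad d_{j_0}(\gamma(t),\gamma'(t'))\le r .
\]
Also partition $M$ into $O(e^{\e n\dim M})$ cells of diameter at most $e^{-\e n}$. Classify the curves $\gamma\in\cE_n$ by an index $i$ with $d^u(f^nw_\gamma,f^nw_i)\le2r$, by the cells of $(\gamma,t_\gamma)$ and $\Phi^n(\gamma,t_\gamma)$, and by the cell of $\gamma(0)$. There are at most $Cke^{\e n\dim M}$ classes, with $C$ independent of $n$.

Let $\gamma,\gamma'$ be in the same class. Then $d_n(w_\gamma,w_{\gamma'})\le4r$. Using (i) after time $j_0$ and the partition before it, we get $d_n(\gamma(t_\gamma),\gamma'(t_{\gamma'}))\le5r$. Lemma~\ref{l.slide} with $\rho=5r$ gives $s_0$ with $|s_0|\le Ke^{-\e n}$ and $d_n(\gamma(0),\gamma'(s_0))\le10Kr$. By (ii) and Lemma~\ref{l.slow},
\[
d_n(\gamma(0),\gamma'(0))\le10Kr+Ke^{-\e n/4}<11Kr .
\]
So by (ii) each class has outer measure at most $Re^{-nh_1}$. Therefore $n^{-2}\le CRk\,e^{n(\e\dim M-h_1)}$, which gives $k\ge e^{nh}$ for large $n$.
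\end{proof}

\subsection{The dynamics along typical center curves}

An \emph{invariant graph} is a Borel function $c:\cC\to\RR$ with $c(F\gamma)=\alpha_\gamma(c(\gamma))$ for $\hat\mu$-almost every $\gamma$. The zero function is one, and so is the maximum of two invariant graphs. Hence the essential supremum $c^+\ge0$ of all invariant graphs is an increasing limit of invariant graphs. By ergodicity, either $c^+=+\infty$ almost everywhere or $c^+$ is itself an invariant graph. Define the essential infimum $c^-\le0$ in the same way.

Suppose that both are finite. The \emph{upper side} consists of the heights $t>c^+(\gamma)$, and the \emph{lower side} of the heights $t<c^-(\gamma)$. On the upper side the dynamics is given by the increasing maps
\[
\beta_\gamma^n(u)=\alpha^n_\gamma(c^+(\gamma)+u)-c^+(F^n\gamma),\qquad u\ge0 .
\]
By maximality of $c^+$, the only non-negative invariant graph of $\beta$ is zero. We say that the upper side is
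\begin{itemize}
\item \emph{attracting for $f$} if, for every $\e>0$ and every set $A$ of positive measure, almost every $\gamma$ has this property: for each $u>0$ there are infinitely many $n\ge0$ with $F^n\gamma\in A$ and $\beta^n_\gamma(u)<\e$;
\item \emph{escaping for $f$} if, for almost every $\gamma$, we have $\sup_{n\ge0}\beta_\gamma^n(u)=\infty$ for all $u>0$.
\end{itemize}
The definitions for the lower side and for $f^{-1}$ are symmetric.

\begin{Lemma}\label{l.sides}
A side which is not attracting for $f$ is attracting for $f^{-1}$ and escaping for $f$. The same holds with $f$ and $f^{-1}$ exchanged.
\end{Lemma}

\begin{proof}
Suppose that the upper side fails to be attracting for $f$, with data $A,\e$. Let $\Theta(\gamma)$ be the set of $u>0$ such that
\begin{equation}\label{e.eventually}
\beta^n_\gamma(u)\ge\e\quad\text{for all large $n$ with }F^n\gamma\in A .
\end{equation}
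This set is a half-line when it is non-empty, and $\beta^1_\gamma(\Theta(\gamma))=\Theta(F\gamma)$. It is non-empty on a set of positive measure, hence almost everywhere. So $\inf\Theta$ is an invariant graph of $\beta$, and it vanishes. Thus \eqref{e.eventually} holds for almost every $\gamma$ and all $u>0$.

Suppose that the side also fails to be attracting for $f^{-1}$, with data $A',\e'$. For large $n_0$ there are subsets $A'_0\subset A'$ and $A_0\subset A$ of positive measure such that, for $n\ge n_0$,
\begin{align*}
\beta_\gamma^n(\e'/2)&\ge\e&&\text{if }\gamma\in A'_0\text{ and }F^n\gamma\in A,\\
\beta_\gamma^{-n}(\e/2)&\ge\e'&&\text{if }\gamma\in A_0\text{ and }F^{-n}\gamma\in A'.
\end{align*}
By ergodicity there are $n\ge n_0$ and $\gamma\in A'_0\cap F^{-n}A_0$. Then $\beta^n_\gamma(\e')\le\e/2<\beta^n_\gamma(\e'/2)$, which contradicts monotonicity.

To prove escape, fix an integer $R\geq1$ and put $b(\gamma)=\inf_{n\ge0}(\beta_\gamma^n)^{-1}(R)\le R$. Since $\beta^1_\gamma(b(\gamma))\le b(F\gamma)$, the functions
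\[
b_n(\gamma)=\beta^n_{F^{-n}\gamma}\big(b(F^{-n}\gamma)\big)
\]
decrease with $n$. Their limit is an invariant graph of $\beta$, so it is zero. Hence $\beta^n_\gamma(b(\gamma))=b_n(F^n\gamma)$ tends to zero in measure.

If $b>0$ on a set of positive measure, \eqref{e.eventually} gives $n_0$ and a set $B$ of positive measure with $b_n\circ F^n\ge\e$ on $B\cap F^{-n}A$ for all $n\ge n_0$. By ergodicity $\hat\mu(B\cap F^{-n}A)$ does not tend to zero, a contradiction. So $b=0$ almost everywhere. As $R$ is arbitrary, the side is escaping.
\end{proof}

Reversing the orientation of all curves commutes with $F$ and exchanges the two sides. Up to this symmetry, Lemma~\ref{l.sides} leaves three cases.
\begin{enumerate}
\item[(I)] $c^+=+\infty$.
\item[(II)] $c^\pm$ are finite, and both sides are attracting for $f$, or both are attracting for $f^{-1}$.
\item[(III)] $c^\pm$ are finite. For $f$, the lower side is attracting and the upper side is escaping. For $f^{-1}$, the upper side is attracting and the lower side is escaping.
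\end{enumerate}

In case (I), let $\cG$ be a sequence of invariant graphs increasing to infinity. Otherwise let $\cG=\{c^-,c^+\}$. Refine the topology of $\cC$ by making the functions in $\cG$ continuous. The new topology has a countable base of Borel sets. After discarding a null set, we get an $F$-invariant set $X$, with this topology, such that:
\begin{itemize}
\item every non-empty open subset of $X$ has positive measure, and every orbit in $X$ visits it infinitely often in both directions of time;
\item the invariance and the ordering of the graphs in $\cG$, and the escaping properties, hold at every point of $X$;
\item the attracting properties hold at every point of $X$, for all $\e>0$ and all non-empty open $A\subset X$.
\end{itemize}
From now on, closeness in $X$ refers to this topology.

For $c\le c'$ in $\cG$ and $\gamma_*\in X$, write $\gamma_*[c,c']=\gamma_*([c(\gamma_*),c'(\gamma_*)])$. Following the returns of $\gamma\in X$ to smaller and smaller neighborhoods of $\gamma_*$, we obtain
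\begin{equation}\label{e.return}
\pi(\omega(\gamma,t))\cap\gamma_*[c,c']\ne\emptyset\qquad\text{whenever }c(\gamma)\le t\le c'(\gamma).
\end{equation}
When $(c,c')=(c^-,c^+)$, the same conclusion holds for all $t$ on a side which is attracting for $f$.

\subsection{Proof of Theorem~\ref{t.key}}

\paragraph{Case (I).}
Fix $\gamma_*\in X$ and put $\delta=r/(20K^2)$. Since $M$ is compact, there are $c\le c'\le c''$ in $\cG$ whose values at $\gamma_*$ are at least $1$ apart, and for which the three corresponding points of $\gamma_*$ are within $\delta$ of each other. Let $H$ be the closed $\delta$-neighborhood of $\gamma_*[c,c'']$.

Let $x\in H$, and choose $t_0\in[c(\gamma_*),c''(\gamma_*)]$ with $d(x,\gamma_*(t_0))\le\delta$. If $t_0$ is within $3K\delta$ of an end of this interval, then $x$ is within $5K\delta$ of $\gamma_*(c'(\gamma_*))$, and we replace $t_0$ by $c'(\gamma_*)$. In either situation, Lemma~\ref{l.local}(b) gives, for all $\gamma\in X$ close to $\gamma_*$, a point $w\in\cF^u(x)\cap\cF^s(\gamma(t))$ with
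\[
d^u(x,w)\le6K^2\delta<r/2\qquad\text{and}\qquad c(\gamma)<t<c''(\gamma).
\]
By \eqref{e.return}, $x$ is $(\Int H)$-good. Proposition~\ref{p.good} gives the branching system.

\paragraph{Case (II).}
Replacing $f$ by $f^{-1}$ if necessary, assume that both sides are attracting for $f$. With $\delta$ as above, let $H$ be the closed $\delta$-neighborhood of $\gamma_*[c^-,c^+]$. The conclusion of \eqref{e.return} now holds for every $t$. By Lemma~\ref{l.local}(b), all points of $H$ are $(\Int H)$-good, and Proposition~\ref{p.good} applies again.

\paragraph{Case (III).}
Under the hypothesis of Theorem~\ref{t.C}, the unit speed parametrizations of the center leaves form a compact invariant subset of $\cC$ which projects onto $M$. We choose $\hat\mu$ on this subset. Then no side is escaping for $f$, so case (III) does not occur.

Assume therefore that $f$ is $\eta$-transitive. Consider the $f$-invariant sets
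\[
S=\bigcup_{\gamma\in X}\ \bigcup_{t<c^+(\gamma)}\cF^s(\gamma(t)),\qquad
U=\bigcup_{\gamma\in X}\ \bigcup_{t>c^-(\gamma)}\cF^u(\gamma(t)).
\]

\begin{Lemma}\label{l.obstruction}
In case (III), suppose that $f$ has no branching system of rate larger than $a$.
\begin{enumerate}
\item[(1)] For every $\gamma\in X$, the leaf $\cF^u(\gamma(c^+(\gamma)))$ is disjoint from $S$.
\item[(2)] For every $\delta>0$ there are $\gamma\in X$, $t\in\RR$ and $q\in M$ such that
\[
\ell\le t-c^+(\gamma)\le\Lambda\ell,\qquad d(q,\gamma(t))\le\delta,\qquad\cF^u_{r_0}(q)\cap S=\emptyset .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Z$ be the set of points $x$ such that $d^u(x,w)<r/2$ for some $w\in S\cap\cF^u(x)$. By Lemma~\ref{l.local}(c), $Z$ is open.

Fix $\gamma_*\in X$ and a small $\theta>0$. Let $H$ be the closed $\theta$-neighborhood of $\gamma_*[c^-,c^+]$. Since the lower side is attracting,
\begin{equation}\label{e.below}
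\pi(\omega(\gamma,t))\cap\Int H\ne\emptyset\qquad\text{for all }\gamma\in X\text{ and }t\le c^+(\gamma).
\end{equation}
By Lemma~\ref{l.local}(c) and the continuity of $c^+$ on $X$, every point of $Z$ is therefore $(\Int H)$-good. By Proposition~\ref{p.good}, some $x\in H$ is not $(\Int H)$-good. In particular $x\notin Z$.

Choose $t_0\le c^+(\gamma_*)$ with $d(x,\gamma_*(t_0))\le\theta$. For all $\gamma\in X$ close to $\gamma_*$ we have $|c^+(\gamma)-c^+(\gamma_*)|<\theta$, and Lemma~\ref{l.local}(b) gives $w\in\cF^u(x)\cap\cF^s(\gamma(t))$ with all three legs of length at most $2K\theta$. Since $x$ is not good, \eqref{e.below} shows that $t>c^+(\gamma)$ for one of these curves. For this curve,
\begin{equation}\label{e.blind}
0<t-c^+(\gamma)\le3K\theta,\qquad c^+(\gamma_*)-t_0\le3K\theta,\qquad\cF^u_{r/4}(w)\cap S=\emptyset .
\end{equation}

As $\theta\to0$, the point $x$ tends to $\gamma_*(c^+(\gamma_*))$, which is therefore not in $Z$. Apply this to $F^{-n}\gamma_*$ and iterate $n$ times. Letting $n\to\infty$ gives (1).

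The upper side is escaping, so there is a first $n\ge0$ with $\alpha_\gamma^n(t)-c^+(F^n\gamma)\ge\ell$. For small $\theta$ this difference is at most $\Lambda\ell$, and $n\to\infty$ as $\theta\to0$. Put $q=f^nw$. Then $q$ is within $2K\theta$ of $\pi\Phi^n(\gamma,t)$, and $\cF^u_{r_0}(q)\subset f^n\cF^u_{r/4}(w)$ once $n$ is large. By \eqref{e.blind}, the pair $\Phi^n(\gamma,t)$ and the point $q$ satisfy (2).
\end{proof}

Suppose now that neither $f$ nor $f^{-1}$ has a branching system of rate larger than $a$. Let $J$ be given by $\eta$-transitivity. Choose $0<\delta\le\eta$ so small that, whenever $d(y,y')\le\delta$, each point of $\cF^s_{r_0/2}(y)$ is within $\eta\Lambda^{-J}$ of $\cF^s_{3r_0/4}(y')$.

Lemma~\ref{l.obstruction} gives $\gamma_1\in X$, $t_1$ and $q$ with
\[
t_1\ge c^+(\gamma_1)+\ell,\qquad d(q,\gamma_1(t_1))\le\delta,\qquad\cF^u_{r_0}(q)\cap S=\emptyset .
\]
Reversing both time and orientation preserves case (III) and exchanges $S$ with $U$. So the lemma also gives $\gamma_2\in X$, $t_2$ and $q'$ such that, with $t_3=c^-(\gamma_2)$,
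\begin{gather*}
\ell\le t_3-t_2\le\Lambda\ell,\qquad d(q',\gamma_2(t_2))\le\delta,\\
\cF^s_{r_0}(q')\cap U=\emptyset,\qquad\cF^s(\gamma_2(t_3))\cap U=\emptyset .
\end{gather*}

Let $p=\gamma_2((t_2+t_3)/2)$. Choose $z\in B(q,\eta)$ and $0\le j\le J$ with $f^jz\in B(p,\eta)$. By Lemma~\ref{l.local}(b) there is $w\in\cF^u_{K\eta}(f^jz)\cap\cF^s_{K\eta}(\gamma_2(t))$ with $t_2<t<t_3$. Note that $d(f^{-j}w,q)\le2K\eta$.

By \eqref{e.eta}, Lemma~\ref{l.local}(d) applies to $w$ and the interval $[t_2,t_3]$. It gives a center arc $\sigma$ through $w$ whose interior lies in $S$. Moreover, for each endpoint $v$ of $\sigma$ there is a point $v'$ with
\begin{equation}\label{e.ends}
d(v,v')\le\eta\Lambda^{-J}\qquad\text{and}\qquad\cF^s_{r_0/4}(v')\cap U=\emptyset .
\end{equation}
Indeed, if $v\in\cF^s(\gamma_2(t_3))$, take $v'=v$. If $v\in\cF^s_{r_0/2}(\gamma_2(t_2))$, take $v'\in\cF^s_{3r_0/4}(q')$, using the choice of $\delta$.

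Extend $f^{-j}\sigma$ to a curve $\tilde\gamma\in\cC$ with $\tilde\gamma(0)=f^{-j}w$. By Lemma~\ref{l.local}(b), there is $s$ with $|s|\le2K^2\eta$ such that $\cF^s(\tilde\gamma(s))$ meets $\cF^u_{r_0}(q)$. As $S$ is a union of stable leaves, $\tilde\gamma(s)\notin S$. But the interior of $f^{-j}\sigma$ lies in $S$. Hence some endpoint $v$ of $\sigma$ satisfies $d(f^{-j}v,f^{-j}w)\le2K^2\eta$. The corresponding point $v'$ satisfies
\[
d(f^{-j}v',\gamma_1(t_1))\le\eta+2K^2\eta+2K\eta+\delta\le6K^2\eta .
\]
Apply Lemma~\ref{l.local}(b) with the roles of the two strong foliations exchanged. The disc $\cF^s_{6K^3\eta}(f^{-j}v')$ meets $\cF^u(\gamma_1(t'))$ for some $t'$ with $|t'-t_1|\le6K^3\eta<\ell$. Then $t'>c^+(\gamma_1)\ge c^-(\gamma_1)$, so the disc meets $U$. Iterating $j$ times, we find that $\cF^s_{6K^3\eta}(v')$ meets $U$. Since $6K^3\eta<r_0/4$, this contradicts \eqref{e.ends}. Theorem~\ref{t.key} is proved. \qed

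\section{Entropy of branching systems: Proofs of the main results}\label{s.proofs}

The main results follow from Theorem~\ref{t.key} and the next statement.

\begin{Theorem}\label{t.use}
Suppose that $f$ has a branching system of rate larger than $a\ge0$, at a scale $r\le\rho_0(f)/4$. Then $\htop>a$ in a $C^1$-neighborhood of $f$, and $f$ has an ergodic measure of entropy exactly $a$.
\end{Theorem}

\subsection{Measures generated by a branching system}

We first record a packing estimate. There is a constant $C_0$ such that, for all $N$ and every family of disjoint $N$-children of one point,
\begin{equation}\label{e.pack}
\text{each child is within $d_N$-distance $4r$ of at most $C_0$ children.}
\end{equation}
Indeed, two such children $y,y'$ satisfy $d^u(y,y')\le2r$. If $d_N(y,y')\le4r$, then Lemma~\ref{l.local}(a) and induction give $d^u(f^jy,f^jy')\le4Kr$ for $j\le N$. The disjoint balls $\cF^u_r(f^Ny')$ then lie in $\cF^u_{5Kr}(f^Ny)$, and their number is bounded by comparing volumes.

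Let $(H,V)$ be a branching system of time $n$ and degree $k$. Associate with it the compact invariant set
\[
Y(V,n)=\bigcup_{j=0}^{n-1}f^j\Big(\bigcap_{i\in\ZZ}f^{in}(\overline V)\Big).
\]
For each $x\in H$ choose a set $T_1(x)$ of $k$ disjoint children satisfying \eqref{e.margin}, and define
\[
T_{m+1}(x)=\bigcup_{y\in T_m(x)}f^{-mn}\big(T_1(f^{mn}y)\big).
\]
The set $T_m(x)$ consists of $k^m$ disjoint $mn$-children of $x$. Their discs are nested from one generation to the next, so each $y\in T_m(x)$ satisfies
\begin{equation}\label{e.margin2}
y\in\cF^u_{r-\delta}(x),\qquad B(f^{mn}y,\delta)\subset H,\qquad B(f^{in}D_{mn}(y),\delta)\subset V\quad(0\le i<m).
\end{equation}
Let $P_{x,m}$ be the uniform probability on $T_m(x)$.

\begin{Lemma}\label{l.tree}
Let $\nu$ be a weak$*$ limit of measures $\frac1m\sum_{i<m}(f^{in})_*P_{x_m,m}$, where $x_m\in H$ and $m\to\infty$ along a subsequence. Then $\nu$ is $f^n$-invariant and supported on $Y(V,n)$, and almost every ergodic component of $\nu$ has entropy at least $\log k$ for $f^n$. In particular $\htop(f,Y(V,n))\ge\frac1n\log k$.
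\end{Lemma}

\begin{proof}
Invariance is clear, and $\nu(\overline V)=1$ by \eqref{e.margin2}. For $i+p\le m$, the measure $(f^{in})_*P_{x,m}$ is an average of measures $P_{x',m-i}$ with $x'\in H$. If a point of $T_{m-i}(x')$ lies in $B_{pn}(z,r)$, then its ancestor in $T_p(x')$ lies in $B_{pn}(z,2r)$. By \eqref{e.pack} there are at most $C_0$ such ancestors, and each accounts for mass $k^{-p}$. Since Bowen balls are open, we get in the limit
\[
\nu(B_{pn}(z,r))\le C_0k^{-p}\qquad\text{for all $z$ and $p$.}
\]
The same bound, with another constant, holds for the normalized restriction of $\nu$ to any $f^n$-invariant set of positive measure. By Theorem~\ref{t.BK}, each such restriction has entropy at least $\log k$ for $f^n$. As entropy is the average of the entropies of the ergodic components, the lemma follows.
\end{proof}

\subsection{Lowering the entropy}

Keeping fewer children lowers the rate, but this does not bound the entropy of $Y(V,n)$, because different points of $H$ use different children. When the center exponent vanishes, a short list of orbit segments can serve all points of $H$.

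\begin{Lemma}\label{l.thin}
Let $0\le a<b$ and $r\le\rho_0(f)/4$. Assume that every ergodic measure of entropy larger than $a$ has zero center exponent. Let $(H,V)$ be a branching system of time $n$ and rate larger than $a$. Then there is a branching system $(H,V')$, of some time $N$ and of rate larger than $a$, such that
\[
Y(V',N)\subset Y(V,n)\qquad\text{and}\qquad\htop(f,Y(V',N))<b .
\]
\end{Lemma}

\begin{proof}
Let $k$ be the degree. Choose $a'>a$ and $\e>0$ with $a'+\e\dim M<\min\{b,\frac1n\log k\}$. We shall take $N=mn$ with $m$ large.

\smallskip
\emph{Step 1: most descendants have small center derivative.} Put $\varphi_j=\log\|Df^j|_{E^c}\|$. We claim that
\begin{equation}\label{e.tame}
\sup_{x\in H}\ \frac1m\int\max_{0\le j\le mn}|\varphi_j|\,dP_{x,m}\longrightarrow0\qquad(m\to\infty).
\end{equation}
Take any points $x_m\in H$ and any subsequence. Pass to a further subsequence defining a measure $\nu$ as in Lemma~\ref{l.tree}. The ergodic components of $\nu$ give ergodic measures of $f$ with entropy larger than $a$, hence with zero center exponent. By the ergodic theorem, $\frac1p\int|\varphi_{pn}|\,d\nu\to0$ as $p\to\infty$. Since $\varphi_j$ is a Birkhoff sum, for each $p$ there is $C_p$ such that
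\[
\max_{0\le j\le mn}|\varphi_j|\le\frac1p\sum_{i<m}|\varphi_{pn}|\circ f^{in}+C_p .
\]
Integrate, divide by $m$, and let first $m$ and then $p$ tend to infinity. This proves \eqref{e.tame}.

Call $y$ \emph{tame} if $\varphi_j(y)\le\e N/2$ for $0\le j\le N$. By \eqref{e.tame}, for large $m$ and all $x\in H$, at least half of the points of $T_m(x)$ are tame.

\smallskip
\emph{Step 2: a list of orbit segments.} Partition $M$ into $O(e^{\e N\dim M})$ cells of diameter at most $e^{-\e N}$, and put $k'=\lceil e^{Na'}\rceil$. By \eqref{e.pack}, each $T_m(x)$ contains at least $k^m/(2C_0)$ tame points at mutual $d_N$-distances larger than $4r$. For large $m$, some cell contains $k'$ of them.

Call a cell $Q$ \emph{rich} if, for some $x\in H$, it contains $k'$ tame points of $T_m(x)$ separated in this way. For each rich cell fix one such set $W_Q$. Let $W$ be the union of these sets. For large $m$ we have $\frac1N\log\#W<b$. Define
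\[
V'=\bigcap_{i<m}f^{-in}V\ \cap\ \bigcup_{w\in W}B_N(w,2r).
\]
Then $Y(V',N)\subset Y(V,n)$. For every $p$, the set $Y(V',N)$ is covered by $N(\#W)^{p+1}$ sets of $d_{pN}$-diameter at most $4r$. So its entropy is less than $b$, by Theorem~\ref{t.usc}.

\smallskip
\emph{Step 3: $(H,V')$ is a branching system.} Let $x\in H$. By Step 2, some $y\in T_m(x)$ lies in a rich cell $Q$. For $w\in W_Q$, apply Lemma~\ref{l.local}(b) to $y$ and a center curve through $w$. We get $w'\in\cF^u(y)$, joined to $w$ by a stable leg and a center leg. These two legs and $d^u(y,w')$ are at most $Ke^{-\e N}$. Since $w$ is tame, Lemma~\ref{l.slow} gives
\[
d_N(w,w')\le2Ke^{-\e N/4}.
\]
For large $m$, the $k'$ points $w'$ are therefore more than $2r$ apart for $d_N$, so their discs $D_N(w')$ are disjoint. By \eqref{e.margin2} for $y$, they are $N$-children of $x$. By \eqref{e.margin2} for $w$, they land in $\Int H$. Also $D_N(w')\subset B_N(w,2r)$.

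Finally, if $d(z,z')$ is small enough, then $D_p(z')\subset B(D_p(z),\delta)$ for all $p\ge0$. For large $p$ this holds because both discs are tiny, and for the remaining $p$ it holds by uniform continuity. Hence, for large $m$ and $0\le i<m$,
\[
f^{in}D_N(w')=D_{N-in}(f^{in}w')\subset B(f^{in}D_N(w),\delta)\subset V .
\]
Thus $D_N(w')\subset V'$. The new system has degree $k'$, so its rate is at least $a'>a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.use}]
The branching system persists under $C^1$-perturbation. Lemma~\ref{l.tree}, applied to the nearby diffeomorphisms, gives the first assertion.

If some ergodic measure with non-zero center exponent has entropy larger than $a$, the second assertion follows from Theorem~\ref{t.horse}. Otherwise, apply Lemma~\ref{l.thin} repeatedly. Together with Lemma~\ref{l.tree}, it gives compact invariant sets $Y_1\supset Y_2\supset\cdots$ with
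\[
a<\htop(f,Y_i)<a+1/i .
\]
Choose an invariant measure of entropy larger than $a$ on each $Y_i$, and let $\nu$ be an accumulation point of these measures. It is supported on $Y=\bigcap_iY_i$, and $h_\nu(f)\ge a$ by Theorem~\ref{t.usc}. On the other hand $\htop(f,Y)\le a$. Hence almost every ergodic component of $\nu$ has entropy exactly $a$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t.A} and \ref{t.C} and of Corollary~\ref{c.B}}

\begin{proof}[Proof of Theorems~\ref{t.A} and \ref{t.C}]
Take the given diffeomorphism as $f_0$, and define $\cU_0$ and $\eta$ as above. For Theorem~\ref{t.A}, let $\cU$ be the set of $\eta$-transitive elements in the interior of $\cU_0$. It is an open neighborhood of $f_0$. Let $g$ be any element of $\cU$. For Theorem~\ref{t.C}, let $g=f_0$.

By Theorem~\ref{t.usc}, $\htop$ is upper semi-continuous at $g$, and $g$ has an ergodic measure $\mu$ of entropy $\htop(g)$. Let $0\le a<\htop(g)$. If $\chi^c(\mu)\ne0$, apply Theorem~\ref{t.horse}. If $\chi^c(\mu)=0$, apply Theorem~\ref{t.key} at a scale $r\le\min\{\rho_0(g),\rho_0(g^{-1})\}/4$, and then apply Theorem~\ref{t.use} to $g$ or to $g^{-1}$. Inversion preserves both metric and topological entropy.

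In both cases $g$ has an ergodic measure of entropy $a$, and $\htop>a$ near $g$. Since $a$ is arbitrary, $\htop$ is also lower semi-continuous at $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.B}]
Take the union of the neighborhoods given by Theorem~\ref{t.A}. An accessible volume-preserving diffeomorphism is transitive by Brin's theorem \cite{Br}, so it belongs to this union. Accessibility is $C^k$-dense among volume-preserving partially hyperbolic $C^k$ diffeomorphisms with one-dimensional center \cite{RRU}.
\end{proof}

\begin{Remark}\label{r.left}
Cases (I) and (II) used no hypothesis on $f\in\PH$. So if $\htop$ is discontinuous at $f$, or if $f$ lacks the intermediate entropy property, there is $a<\htop(f)$ with the following property. Every ergodic measure of entropy larger than $a$ has zero center exponent, and all its ergodic lifts are in case (III), up to orientation. We do not know whether this can happen for a diffeomorphism which is not transitive.
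\end{Remark}

\begin{thebibliography}{DFPV}

\bibitem[Bo]{Bo} R. Bowen, Entropy-expansive maps. \emph{Trans. Amer. Math. Soc.} {\bf164} (1972), 323--331.

\bibitem[Br]{Br} M. Brin, Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature. \emph{Funct. Anal. Appl.} {\bf9} (1975), 8--16.

\bibitem[BBI]{BBI} M. Brin, D. Burago and S. Ivanov, On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group. In \emph{Modern dynamical systems and applications}, Cambridge Univ. Press, 2004, 307--312.

\bibitem[BK]{BK} M. Brin and A. Katok, On local entropy. In \emph{Geometric dynamics}, Lecture Notes in Math. 1007, Springer, 1983, 30--38.

\bibitem[CK]{CK} F. Colonius and C. Kawan, Invariance entropy for control systems. \emph{SIAM J. Control Optim.} {\bf48} (2009), 1701--1721.

\bibitem[C]{C} S. Crovisier, Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems. \emph{Ann. of Math.} (2) {\bf172} (2010), 1641--1677.

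\bibitem[DFPV]{DFPV} L. J. D\'iaz, T. Fisher, M. J. Pacifico and J. Vieitez, Entropy-expansiveness for partially hyperbolic diffeomorphisms. \emph{Discrete Contin. Dyn. Syst.} {\bf32} (2012), 4195--4207.

\bibitem[DGRZ]{DGRZ} L. J. D\'iaz, K. Gelfert, M. Rams and J. Zhang, Full flexibility of entropies among ergodic measures for partially hyperbolic diffeomorphisms. arXiv:2505.03079.

\bibitem[DGS]{DGS} L. J. D\'iaz, K. Gelfert and B. Santiago, Weak$*$ and entropy approximation of nonhyperbolic measures: a geometrical approach. \emph{Math. Proc. Cambridge Philos. Soc.} {\bf169} (2020), 507--545.

\bibitem[Ge]{Ge} K. Gelfert, Horseshoes for diffeomorphisms preserving hyperbolic measures. \emph{Math. Z.} {\bf283} (2016), 685--701.

\bibitem[Go]{Go} N. Gourmelon, Adapted metrics for dominated splittings. \emph{Ergodic Theory Dynam. Systems} {\bf27} (2007), 1839--1849.

\bibitem[Gr]{Gr} C. Grillenberger, Constructions of strictly ergodic systems. I. Given entropy. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} {\bf25} (1973), 323--334.

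\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HSX]{HSX} Y. Hua, R. Saghin and Z. Xia, Topological entropy and partially hyperbolic diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} {\bf28} (2008), 843--862.

\bibitem[Ka]{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf51} (1980), 137--173.

\bibitem[LO]{LO} J. Li and P. Oprocha, Properties of invariant measures in dynamical systems with the shadowing property. \emph{Ergodic Theory Dynam. Systems} {\bf38} (2018), 2257--2294.

\bibitem[LVY]{LVY} G. Liao, M. Viana and J. Yang, The entropy conjecture for diffeomorphisms away from tangencies. \emph{J. Eur. Math. Soc.} {\bf15} (2013), 2043--2060.

\bibitem[LT]{LT} W. Lin and X. Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three. arXiv:2608.15825.

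\bibitem[Ma]{Ma} S. Martinchich, Global stability of discretized Anosov flows. arXiv:2204.03825.

\bibitem[RRU]{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle. \emph{Invent. Math.} {\bf172} (2008), 353--381.

\bibitem[SY]{SY} R. Saghin and J. Yang, Continuity of topological entropy for perturbation of time-one maps of hyperbolic flows. \emph{Israel J. Math.} {\bf215} (2016), 857--875.

\bibitem[U]{U} R. Ures, Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part. \emph{Proc. Amer. Math. Soc.} {\bf140} (2012), 1973--1985.

\bibitem[W]{W} W. Wu, On the continuity of topological entropy of certain partially hyperbolic diffeomorphisms. arXiv:2108.13840.

\bibitem[YZ]{YZ} D. Yang and J. Zhang, Non-hyperbolic ergodic measures and horseshoes in partially hyperbolic homoclinic classes. \emph{J. Inst. Math. Jussieu} {\bf19} (2020), 1765--1792.

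\bibitem[Z]{Z} J. Zhang, Entropy properties of mostly expanding partially hyperbolic diffeomorphisms. arXiv:2401.12465.

\end{thebibliography}

\end{document}
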